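\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rm}{Remark}

\def\Z{{\mathbb Z}}
\def\CC{{\mathcal C}}

\begin{document}

\title{Three-handles are needed in relative Kirby calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give arbitrarily many framed knots in one closed $3$-manifold whose traces are all diffeomorphic, although every sequence of handle moves from one trace to another must create a $3$-handle. So the cancelling $2/3$-handle pair, which was the key to recognizing Cappell--Shaneson spheres, cannot be eliminated from the handle calculus of $4$-dimensional cobordisms.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

The homotopy $4$-spheres of Cappell and Shaneson \cite{cs} were recognized by a detour. Akbulut and Kirby \cite{ak} removed all $3$-handles from a basic example, and Gompf \cite{g1} identified the result with $S^4$ by putting one back, as half of a cancelling $2/3$-handle pair. Akbulut \cite{a} treated an infinite family in the same way: he attached a cancelling $2$-handle along one circle, and then cancelled a $2$-handle along another circle instead. The later families of \cite{g2}, \cite{ky}, \cite{i} come from the same mechanism.

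Is the detour necessary? Gompf conjectured in \cite{g1} that it is, for his diagrams of the $4$-ball. The question is tied to the Andrews--Curtis and Generalized Property R conjectures \cite{gst} (see \cite{dpy} for recent experiments), and quantum invariants of handle decompositions have been developed with it in view \cite{bp}, \cite{bd}. What is needed is an invariant of the decomposition which is not an invariant of the manifold. We know of no earlier case, with or without a lower boundary, in which a $3$-handle was proved to be necessary. Here we settle the question for cobordisms. We do not settle it for the $4$-ball.

All manifolds are smooth and oriented. A \emph{$2$-handlebody} on a closed $3$-manifold $Y$ is obtained from $Y\times I$ by attaching handles of index at most $2$, and $\partial_+$ denotes its upper boundary. The \emph{trace} $W(k)$ of a framed knot $k\subset Y$ is the case of a single $2$-handle. A \emph{$2$-deformation} is a sequence of isotopies, handle slides, and creations and cancellations of handle pairs, in which no handle of index greater than $2$ occurs. It induces a diffeomorphism which is the identity on $Y$. Two $2$-handlebodies on $Y$ are \emph{$2$-equivalent} if they are related by a $2$-deformation and a diffeomorphism of $Y$.

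\begin{Thm}\label{main}
For each $n\geq 1$ there is a closed $3$-manifold $Y$ containing framed knots $k_0,\dots,k_n$ with the following properties.
\begin{itemize}
\item[(a)] The traces $W(k_i)$ are all diffeomorphic relative to $Y$. One passes from $W(k_{i-1})$ to $W(k_i)$ by creating one $2/3$-handle pair and cancelling another.
\item[(b)] No two of them are $2$-equivalent.
\end{itemize}
\end{Thm}

Turning these traces upside down gives diffeomorphic traces between which every sequence of handle moves must create a $1$-handle.

Part (b) comes from a general inequality. If $A\subset Y$ is a Seifert surface of $k$ which induces its framing, let $\hat A\subset W(k)$ be $A$ capped off by the core of the handle. Then $H_2(W(k))=H_2(Y)\oplus\Z[\hat A]$. Write $\|\cdot\|$ for the Thurston norm.

\begin{Thm}\label{ineq}
Let $k,k'$ be framed knots in a closed irreducible $3$-manifold $Y$, with connected Seifert surfaces $A,A'$ of genera $g,g'\geq1$ inducing their framings. Let $f:W(k)\to W(k')$ be induced by a $2$-deformation, and orient the surfaces so that $\xi=f_*[\hat A]+[\hat A']$ lies in $H_2(Y)$. Then
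\[
\|\xi\|\leq 2g+2g'-2 .
\]
\end{Thm}

So a $2$-deformation behaves as if $A$ and $A'$ could be joined along their boundaries, while a general diffeomorphism does not. To prove this we double the cocores of the $2$-handles. A $2$-deformation then gives a chain of $2$-spheres, each disjoint from the next, and a count of Seiberg--Witten solutions shows that no such chain exists if the inequality fails. The count is Ruberman's \cite{r}, and we evaluate it by the gluing formula of Baraglia and Konno \cite{bk}. The idea of attaching such counts to configurations of disjoint surfaces is Konno's \cite{ko}, building on the estimate of Kronheimer and Mrowka \cite{km1}. The examples are made from the dualizable patterns of \cite{br}, \cite{gm}, \cite{mp}, used upside down.

\section{The proof}

\subsection{The knots}

Fix a link $L=L_\alpha\cup L_\beta$ in $S^1\times S^2$ such that each component is isotopic to $S^1\times pt$, but no embedded sphere meets each component in exactly one point. For example, take $L_\alpha=S^1\times pt$, and let $L_\beta$ be a dualizable pattern of wrapping number greater than one in the complementary solid torus. (\emph{Dualizable} means that $L_\beta$ is isotopic to $S^1\times pt$ in $S^1\times S^2$. By \cite{mp} some dualizable patterns do not act on knots by connected sum, and these have wrapping number greater than one.) Let $N$ be the exterior of $L$, and let $\alpha,\beta\subset\partial N$ be the two meridians, framed by the boundary tori.

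\begin{Lem}\label{ab}
If $N$ is embedded in a closed $3$-manifold $Y$, then $W(\alpha)$ and $W(\beta)$ are diffeomorphic relative to $Y$, by creating one $2/3$-handle pair and cancelling another.
\end{Lem}

\begin{proof}
Let $N(\alpha)$ and $N(\alpha,\beta)$ be obtained from $N$ by attaching $3$-dimensional $2$-handles along the indicated curves. Surgery on a curve in a surface, with the surface framing, compresses that surface. Hence $N(\alpha)$ lies in $\partial_+W(\alpha)$, and $N(\alpha,\beta)$ lies in $\partial_+W(\alpha\cup\beta)$. Choose an arc $\gamma\subset N$ joining the two boundary tori and missing $\alpha\cup\beta$.

The manifold $N(\alpha)$ is the exterior of $L_\beta$ with a ball removed, so $N(\alpha)-\nu\gamma$ is a solid torus in which $\beta$ bounds a meridian disk. This disk and the core of the handle along $\beta$ form a nonseparating sphere $S_\beta$ in $N(\alpha,\beta)-\nu\gamma$. A $3$-handle attached to $W(\alpha\cup\beta)$ along $S_\beta$ cancels the handle along $\beta$. By symmetry there is a sphere $S_\alpha$ which does the same for $\alpha$.

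Now $N(\alpha,\beta)-\nu\gamma$ is a once punctured $S^1\times S^2$, which has only one nonseparating sphere up to isotopy \cite{l}. So $S_\alpha$ and $S_\beta$ are isotopic, and
\[
W(\alpha)\cong W(\alpha\cup\beta)\cup(\text{$3$-handle})\cong W(\beta).\qedhere
\]
\end{proof}

Let $F_1,F_2$ be closed surfaces of genus $1$ and $2$, and let $F_1^\circ,F_2^\circ$ be obtained by removing a disk from each. Take copies $N_1,\dots,N_n$ of $N$ and form
\[
Y=(S^1\times F_1^\circ)\cup_{T_0}N_1\cup_{T_1}\dots\cup_{T_{n-1}}N_n\cup_{T_n}(S^1\times F_2^\circ).
\]
On each torus $T_i$ we match the distinguished curves of the two adjacent pieces, namely $\alpha$, $\beta$ or $pt\times\partial F^\circ_j$. Call the resulting curve $k_i$, and frame it by $T_i$. Lemma~\ref{ab} gives Theorem~\ref{main}(a).

\subsection{Theorem \ref{ineq} implies Theorem \ref{main}(b)}

The manifold $N$ is the exterior of a knot of winding number one in a solid torus, so it is irreducible with incompressible boundary. Hence $Y$ is irreducible and the $T_i$ are incompressible.

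Let $P\subset N$ be a norm minimizing surface in the class of the punctured $pt\times S^2$. We may assume $\partial P=\alpha\cup\beta$. Both curves lie on one component, since $\alpha\neq0$ in $H_1(N)$. Closed components are zero in $H_2(N,\partial N)$ and can be discarded. The genus $h$ of $P$ is positive, by the choice of $L$. Let $\xi\in H_2(Y)$ be the class of
\[
F_1^\circ\cup P_1\cup\dots\cup P_n\cup F_2^\circ ,
\]
where $P_i\subset N_i$ is a copy of $P$. The Thurston norm is additive along incompressible tori \cite[Proposition 3.5]{en}, so $\|\xi\|=2nh+4$. The knot $k_i$ cuts this surface into Seifert surfaces $A_i\supset F_1^\circ$ and $A_i'\supset F_2^\circ$, of genera $1+ih$ and $2+(n-i)h$. Both induce the framing of $k_i$, and $[\hat A_i]+[\hat A_i']=\xi$.

Killing either $\alpha$ or $\beta$ in $\pi_1N$ kills the other and leaves $\Z$. So for every $i$
\[
\pi_1W(k_i)=\Z\times(\pi_1F_1*\pi_1F_2).
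\]
The group $H_2(W(k_i))$ has a basis consisting of $[\hat A_i]$, $[\hat A_i']$ and six tori $S^1\times(\text{curve in }F_j^\circ)$. Let $\mathcal T$ be the span of these tori. Dividing the fundamental group by its center gives a map
\[
H_2(W(k_i))\to H_2(\pi_1F_1*\pi_1F_2)=\Z^2,
\]
which has kernel $\mathcal T$ and sends $[\hat A_i],[\hat A_i']$ to the standard basis. By the Kurosh theorem, an automorphism of $\pi_1F_1*\pi_1F_2$ takes each factor to a conjugate of itself. Therefore any diffeomorphism $W(k_i)\to W(k_j)$ sends $[\hat A_i]$ to $\pm[\hat A_j]$ modulo $\mathcal T$.

Suppose that $i<j$, that $\varphi$ is a diffeomorphism of $Y$, and that there is a $2$-deformation from $W(\varphi k_i)$ to $W(k_j)$. Apply Theorem~\ref{ineq} to $\varphi(A_i)$ and $A_j'$. For some $\tau\in\mathcal T$ we get
\[
\|\xi+\tau\|\leq 2nh+4-2(j-i)h<\|\xi\| .
\]
This is impossible, because the norm vanishes on $\mathcal T$. It remains to prove Theorem~\ref{ineq}.

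\subsection{Cocores}

Let $W=W(k)$, so that $H_2(W,\partial_+W)\cong\Z$. Call a properly embedded disk with boundary in $\partial_+W$ \emph{essential} if it is nonzero in this group.

\begin{Lem}\label{chain}
Let $f:W\to W(k')$ be induced by a $2$-deformation, and let $D,D'$ be the cocores of the $2$-handles of the two traces. Then there are essential disks $D=D_0,D_1,\dots,D_r=f^{-1}(D')$ in $W$, each of which can be isotoped off the next.
\end{Lem}

\begin{proof}
Regard each stage of the deformation as a handle decomposition of $W$. The dual decomposition, built on $\partial_+W$, has no handles of index less than $2$. So the cocores of the $2$-handles generate $H_2(W,\partial_+W)$, and at least one of them is essential. Choose one at each stage.

Isotopies, and slides of $1$-handles, preserve the cocores up to isotopy. So does the creation or cancellation of a pair (after the other handles have been slid off it), except for an inessential cocore which appears or disappears. Turned upside down, a slide of a $2$-handle $h_1$ over a $2$-handle $h_2$ is a slide of the dual of $h_2$ over the dual of $h_1$. It replaces the cocore of $h_2$ by a band sum of parallel copies of the cocores of $h_1$ and $h_2$, and it preserves the others. In every case an essential cocore after the move can be isotoped off all the cocores before the move.
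\end{proof}

\subsection{Chambers}

Let $Z$ be a closed simply connected $4$-manifold with $b^+\geq3$. Let $c\in H^2(Z)$ be characteristic, with $c^2=2\chi(Z)+3\sigma(Z)-4$. Then the Seiberg--Witten moduli space of the corresponding spin$^c$ structure has formal dimension $-1$.

A \emph{parameter} is a metric together with a closed $2$-form $\omega$. Its equations, for a spinor $\phi$ and a connection $a$ on the determinant line, are
\[
D_a\phi=0,\qquad (F_a-i\omega)^+=q(\phi),\qquad\text{where } |q(\phi)|^2=|\phi|^4/8 .
\]
Every self-dual perturbation occurs as some $\omega^+$. Call a parameter \emph{empty} if it has no solutions, reducible or not. A \emph{chamber} is a path component of the set of empty parameters.

For two chambers, count modulo $2$ the solutions over a generic path of parameters from one to the other. Since $b^+\geq 3$, this number does not depend on the path \cite{r}. It is additive under concatenation, and natural under orientation preserving diffeomorphisms.

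Call a closed connected oriented surface $\Sigma\subset Z$ with trivial normal bundle an \emph{obstacle} if it is of one of the following types:
\begin{itemize}
\item[(I)] $|c\cdot\Sigma|>\max(0,2g(\Sigma)-2)$;
\item[(II)] $\Sigma$ is a sphere, $[\Sigma]\neq0$ and $c\cdot\Sigma=0$.
\end{itemize}
Choose a metric which contains a product neck $[0,1]\times S^1\times\Sigma$ around $\Sigma$, where $S^1$ has length one and $\Sigma$ has constant curvature and area one. In type I take $\omega=0$. In type II take a closed form $\omega$ which equals $\epsilon\,\mathrm{vol}_\Sigma$ on the neck, with $0<\epsilon\leq1$. Then stretch the neck to $[0,R]\times S^1\times\Sigma$.

\begin{Lem}\label{neck}
For large $R$ these parameters are empty, and they lie in a chamber $\CC(\Sigma)$ which depends only on the oriented isotopy class of $\Sigma$. Suppose that $\Sigma_1,\Sigma_2$ are disjoint obstacles, either both of type I, or both of type II with $[\Sigma_2]$ a positive rational multiple of $[\Sigma_1]$. Then $\CC(\Sigma_1)=\CC(\Sigma_2)$.
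\end{Lem}

\begin{proof}
Given a solution, put $\Omega=-iF_a-\omega$. This is a closed real form in the class $\pm2\pi c-[\omega]$. Put $\lambda=\max(0,2\sqrt2\,|\omega^+|-s)$, where $s$ is the scalar curvature. The Weitzenb\"ock formula and the Cauchy--Schwarz inequality give $\int|\phi|^4\leq\int\lambda^2$. Hence
\begin{equation}\label{est}
\int_Z|\Omega|^2=2\int_Z|\Omega^+|^2-[\Omega]^2\leq\frac14\int_Z\lambda^2-[\Omega]^2 .
\end{equation}
On the neck $s=4\pi(2-2g(\Sigma))$, so the neck contributes $4\pi^2\max(0,2g(\Sigma)-2)^2R$ to the right side. It contributes at least $([\Omega]\cdot\Sigma)^2R$ to the left side, and $([\Omega]\cdot\Sigma)^2$ equals $4\pi^2(c\cdot\Sigma)^2$ in type I and $\epsilon^2$ in type II. Thus $\kappa R\leq\mathrm{const}$, where $\kappa>0$ and the constant are independent of $R$. Both can be taken uniform over compact families of choices.

So the parameters are empty for large $R$. For a fixed framing of the normal bundle the choices form a path connected space, so they determine one chamber. It is unchanged by isotopy.

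For disjoint $\Sigma_1,\Sigma_2$, choose a parameter with necks around both. In type II the hypothesis on homology classes provides a suitable $\omega$. For neck lengths $R_1,R_2$, inequality \eqref{est} gives $\kappa_1R_1+\kappa_2R_2\leq\mathrm{const}$. So for large $R$ the path $(R,1)\to(R,R)\to(1,R)$ of neck lengths consists of empty parameters, and the two chambers agree. Applying this to a parallel copy of $\Sigma$ shows that $\CC(\Sigma)$ is also independent of the framing.
\end{proof}

We write $\langle\Sigma_1,\Sigma_2\rangle_c\in\Z/2$ for the count between $\CC(\Sigma_1)$ and $\CC(\Sigma_2)$. Reversing the orientation of an obstacle of type I does not change its chamber. In type II it reverses the sign of the perturbation, and we will see that this matters.

\subsection{A closed manifold containing $Y$}

The next lemma is a variant of the embedding theorem in \cite{km2}.

\begin{Lem}\label{cap}
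Let $Y$ be closed and irreducible, and let $\xi\in H_2(Y)$ have $\|\xi\|>0$. Then $Y$ is a separating hypersurface in a closed simply connected $4$-manifold $M$ with $b^+\geq3$, which carries a characteristic class $K$ such that:
\begin{itemize}
\item[(i)] $K^2=2\chi(M)+3\sigma(M)$ and $SW_M(K)$ is odd;
\item[(ii)] $K\cdot\xi=\|\xi\|$;
\item[(iii)] $M$ contains a genus $2$ surface $B$ with $B\cdot B=0$ and $K\cdot B=2$.
\end{itemize}
\end{Lem}

\begin{proof}
By Gabai \cite{ga1}, $Y$ has a taut foliation whose Euler class takes the value $-\|\xi\|$ on $\xi$. By Eliashberg and Thurston \cite{et} (see also \cite{bo}), $Y\times I$ has a symplectic form with weakly convex boundary, whose first Chern class is this Euler class. Following Etnyre \cite{e}, attach symplectic $2$-handles so that both ends become homology spheres, and deform the form so that the ends are strongly convex.

Every closed contact $3$-manifold has a simply connected symplectic cap which contains the Gompf nucleus of the $K3$ surface \cite{emm}. Glue such a cap to each end. The result is a closed symplectic manifold $M'$. It is simply connected, because either end carries the fundamental group of the middle piece. The two nuclei give $b^+\geq2$, and $b^+$ is odd. By Taubes \cite{t}, plus or minus the canonical class is a class $K'$ satisfying (i) and (ii).

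In a nucleus, resolve the union of two fibers and a section. This gives a genus $2$ surface $B'$ of square $2$, and $K'\cdot B'=0$ by the adjunction inequality. Blow up two points of $B'$ to get $M$. Let $B$ be the proper transform, in the class $B'-E_1-E_2$, and let $K=K'+E_1+E_2$. The blow-up formula preserves (i).
\end{proof}

\subsection{Dual surfaces}

Fix $(M,K)$ as in Lemma~\ref{cap}. Let $Z$ be obtained from $M$ by surgery on a circle, with oriented belt sphere $C$. Then $H_2(M)=C^\perp/C$. Call a characteristic class $c$ on $Z$ a \emph{lift of $K$} if $c\cdot C=0$ and $c$ induces $K$ on $C^\perp/C$. A lift has formal dimension $-1$, and $C$ is an obstacle of type II for it.

\begin{Lem}\label{dual}
There is a $\delta\in\Z/2$, depending only on $(M,K)$, with the following property. For every such $(Z,C)$, every lift $c$, and every obstacle $\Sigma$ of type I which meets $C$ transversely in a single positive point,
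\[
\langle\Sigma,C\rangle_c=
\begin{cases}
\delta&\text{if }c\cdot\Sigma>0,\\
\delta+1&\text{if }c\cdot\Sigma<0.
\end{cases}
\]
\end{Lem}

\begin{proof}
Let $Z_0=M\#(S^2\times S^2)$, with the spheres $S_0=S^2\times pt$ and $C_0=pt\times S^2$. For even $m$ put $c_m=K+m\,PD(C_0)$, so that $c_m\cdot S_0=m$. For $m\neq0$ put $\delta(m)=\langle S_0,C_0\rangle_{c_m}$.

\smallskip
\emph{Step 1: a standard form.} Let $y\in H_2(Z)$ satisfy $y\cdot C=1$ and $y\cdot y=0$. Since $Z-C$ is simply connected, $y$ is represented by an immersed sphere meeting $C$ once. Tubing into parallel copies of $C$ removes its double points and changes its class by a multiple of $C$. Resolving its intersections with further parallel copies restores the class. So $y$ is represented by an embedded sphere $S$ meeting $C$ once.

A neighborhood of $S\cup C$ is a punctured $S^2\times S^2$, and surgery on $C$ turns it into a ball in $M$. This gives a diffeomorphism
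\[
(Z,S,C,c)\cong(Z_0,S_0,C_0,c_m),\qquad m=c\cdot y .
\]

\smallskip
\emph{Step 2: $\langle\Sigma,C\rangle_c=\delta(c\cdot\Sigma)$.} Take $y=[\Sigma]$ in Step 1. Add $g(\Sigma)$ trivial tubes to a parallel copy of $S$, obtaining a surface $\Sigma_S$ disjoint from $S$. The surfaces $\Sigma$ and $\Sigma_S$ are homologous and have the same genus, so they are homotopic in the simply connected manifold $Z$.

Gabai's light bulb theorem \cite[Theorem 9.7]{ga2} applies to an orientable $4$-manifold with no $2$-torsion in its fundamental group. It says that two homotopic surfaces with a common transverse sphere $C$ are isotopic, provided that the fundamental groups of the surfaces minus $C$ map trivially to that of the complement of $C$. Here $Z$ and $Z-C$ are simply connected, so $\Sigma$ is isotopic to $\Sigma_S$. By Lemma~\ref{neck}, $\CC(\Sigma)=\CC(\Sigma_S)=\CC(S)$. Now apply Step 1.

\smallskip
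\emph{Step 3: $\delta(m)=\delta(m+2)$ for $m>0$.} In $Z_0$, tube a parallel copy of $S_0$ to the surface $B$ of Lemma~\ref{cap}. The result $\Sigma$ has genus $2$ and square zero, and $c_m\cdot\Sigma=m+2>2$. So it is an obstacle of type I. It misses $S_0$ and meets $C_0$ once. Lemma~\ref{neck} and Step 2 give
\[
\delta(m)=\langle\Sigma,C_0\rangle_{c_m}=\delta(m+2).
\]

\smallskip
\emph{Step 4: $\delta(-m)=\delta(m)+1$.} Let $\rho$ be the diffeomorphism of $Z_0$ which is the identity on $M$ and a product of two reflections on $S^2\times S^2$, straightened near the connected sum point. We arrange that it takes $S_0$ to $-S_0$ and $C_0$ to $-C_0$. It exchanges $c_m$ and $c_{-m}$.

The gluing formula of Baraglia and Konno \cite{bk} says that the mod $2$ count for $c_0$, along a path from an empty parameter to its image under $\rho$, equals $SW_M(K)$. Hence $\langle C_0,-C_0\rangle_{c_0}=1$. Step 1, applied to $(Z_0,C_0,c_m)$ and $y=[S_0]-\frac m2[B]$, gives $(Z_0,C_0,c_m)\cong(Z_0,C_0,c_0)$. So $\langle C_0,-C_0\rangle_{c_m}=1$ for all even $m$. Applying $\rho$ once more,
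\[
\delta(-m)=\langle S_0,-C_0\rangle_{c_m}=\langle S_0,C_0\rangle_{c_m}+\langle C_0,-C_0\rangle_{c_m}=\delta(m)+1 .
\]
The lemma follows, with $\delta=\delta(2)$.
\end{proof}

\subsection{Proof of Theorem \ref{ineq}}

Suppose the inequality fails. The norm is even, so $\|\xi\|\geq2g+2g'$. Let $M=M_1\cup_YM_2$ and $K$ be given by Lemma~\ref{cap}, with $\partial M_1=Y$. Put $W=W(k)$, and insert the double of $W$ along $\partial_+W$ between the two halves of $M$:
\[
Z=M_1\cup_Y W\cup_{\partial_+W}\overline W\cup_Y M_2 .
\]
This is $M$ surgered along $k$, and the belt sphere $C$ is the double of the cocore $D$. Define $Z'$ in the same way from $W(k')$. Doubling $f$ gives a diffeomorphism $Z\to Z'$ which is the identity on $M_1$ and $M_2$. So $Z$ is also $M$ surgered along $k'$, with belt sphere $C'$ the double of $f^{-1}(D')$. Orient $C$ so that $\hat A\cdot C=1$, and orient $C'$ so that $[C']=[C]$.

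The two descriptions give the same identification of $C^\perp/C$ with $H_2(M)$. Indeed, a class in $H_2(M)$ is represented by a cycle which crosses a collar of $Y$ in $\gamma\times I$, for a $1$-cycle $\gamma$ missing $k\cup k'$. The chains $f(\gamma\times I)$ and $\gamma\times I$ in $W(k')$ differ by a class in $H_2(W(k'),\partial_+)=\Z[D']$. So their doubles differ by a multiple of the belt sphere. In particular, a lift of $K$ for $C$ is also a lift of $K$ for $C'$.

Let $\Sigma$ be $\hat A$, pushed into the interior of $W$. Let $\Sigma'$ be the mirror image of $f^{-1}(\hat A')$, pushed into the interior of $\overline W$. These surfaces are disjoint. Since $A$ and $A'$ induce the framings, both capped surfaces can be isotoped into the upper boundaries of their traces. Hence $\Sigma$ and $\Sigma'$ have square zero, and $[\Sigma]+[\Sigma']=\xi$ in $H_2(Z)$. The surface $\Sigma$ meets $C$ in one positive point. Since $\xi\cdot C=0$, the surface $-\Sigma'$ meets $C'$ in one positive point.

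The classes $[\Sigma]$ and $[C]$ span a hyperbolic summand of $H_2(Z)$, so there is a lift $c$ of $K$ with $c\cdot\Sigma=2g$. Then
\[
c\cdot\Sigma'=K\cdot\xi-2g\geq2g' .
\]
Thus $\Sigma$ and $\Sigma'$ are obstacles of type I. Lemma~\ref{dual}, applied to $(C,\Sigma)$ and to $(C',-\Sigma')$, gives
\begin{equation}\label{differ}
\langle\Sigma,C\rangle_c=\delta,\qquad\langle\Sigma',C'\rangle_c=\delta+1 .
\end{equation}

On the other hand, $\CC(\Sigma)=\CC(\Sigma')$ by Lemma~\ref{neck}, since these surfaces are disjoint. Now double the disks of Lemma~\ref{chain}. This gives spheres from $C$ to $C'$ with trivial normal bundles, each of which can be isotoped off the next. Suitably oriented, each represents a positive multiple of $[C]$, so each is an obstacle of type II. By Lemma~\ref{neck} again, $\CC(C)=\CC(C')$. So the two counts in \eqref{differ} are equal, a contradiction. This proves Theorem~\ref{ineq}, and with it Theorem~\ref{main}. \qed

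\begin{Rm}
Handle moves enter the obstruction only through Lemma~\ref{chain}. So we have proved more than Theorem~\ref{main}(b): under any diffeomorphism $W(k_i)\cong W(k_j)$ preserving $Y$, with $i\neq j$, the two cocores cannot be joined by a chain of successively disjoint essential disks. The lower boundary is used to glue in a manifold with a nonzero Seiberg--Witten invariant, and the argument does not apply when $Y$ is empty. In particular it does not decide Gompf's conjecture for the $4$-ball, nor whether the $3$-handle can be avoided in the diagrams of \cite{g1} and \cite{a} themselves.
\end{Rm}

\end{document}
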